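\documentclass[11pt]{amsart}

\usepackage{amsfonts, amssymb, amsmath, a4wide}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\YY}{\mathbb{Y}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\nb}{n_{\mathrm{b}}}
\newcommand{\bh}{\boldsymbol{h}}
\newcommand{\mean}[1]{\langle #1 \rangle}
\newcommand{\exend}{\hfill$\Diamond$}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{On the Spectre as a ground state of identical particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

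\begin{document}

\begin{abstract}
  Identical particles in the plane, interacting through a smooth radial
  pair potential of finite range, can be forced to form a quasicrystal,
  and this persists when the potential is perturbed. Specifically, there
  is a non-empty $C^2$-open set of potentials for which no periodic
  configuration minimizes the energy per particle. The minimizers
  converge locally to Delone sets whose translation dynamics is
  topologically conjugate to that of the Spectre tilings, up to rotation
  and scale. These sets have pure-point diffraction with a Fourier module
  of rank $4$. In particular, periodic crystallization is not a generic
  property of radial pair potentials of finite range. The stability comes
  from the second \v{C}ech cohomology of the Spectre tiling space, on
  whose rotation-invariant part the inflation contracts every class of
  mean zero.
\end{abstract}

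\keywords{Crystallization, Quasicrystals, Ground states, Tiling
  cohomology, Monotile}
\subjclass{52C23, 82B21, 37B52, 74G65}

\maketitle

\section{Introduction and previous results}\label{sec:intro}

The Hat and the Spectre, found by Smith, Myers, Kaplan and
Goodman-Strauss \cite{Hat,Spectre}, show that copies of one shape can be
forced into a non-periodic arrangement. Baake, G\"ahler, Maz\'a\v{c} and
Sadun \cite{BGMS} then proved that the Spectre tilings are quasicrystals
in the strong sense of having pure-point spectrum, and computed their
cohomology. In matter, however, the local rules have to come from
forces. The physical counterpart of a monotile is a single species of
point particles whose interaction depends only on distance. Since forces
are never known exactly, one also wants the resulting order to survive a
small change of the interaction.

For a pair potential $V$, the energy of a configuration
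$X=\{p_1,\dots,p_N\}$ in $\RR^2$ is
\[
   E(X) \, = \sum_{i<j} V\bigl(|p_i-p_j|\bigr).
\]
The \emph{crystallization conjecture} asserts that, for reasonable $V$,
the minimizers become periodic as $N\to\infty$; see \cite{Radin87,BLe}
for surveys. Heitmann and Radin \cite{HR} proved this for sticky discs,
and Theil \cite{Theil} proved that the triangular lattice is
asymptotically optimal for a class of potentials of Lennard-Jones type.

Less is known in the opposite direction. In one dimension, periodicity
can be destroyed by a small perturbation \cite{HaR}. Radin \cite{Radin86}
built a planar model with several species that has quasiperiodic but no
periodic ground states. The potentials of S\"ut\H{o} \cite{Suto}, which
have infinite range, admit non-periodic ground states alongside periodic
ones. Lattice gases that come from aperiodic tile sets can lose their
ground states under arbitrarily small perturbations \cite{MR}.
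Mi\c{e}kisz \cite{Mie} identified the \emph{strict boundary property} as
the condition that prevents this, and gave an example that is stable under
nearest-neighbor perturbations; see \cite{MT} for a recent lattice model
at positive temperature. For one species with a radial potential,
quasicrystals have been seen in simulations \cite{ET,EDPG}, where it is
delicate to tell stable from metastable structures \cite{DDN}. We know of
no such potential, in dimension two or higher, that has been proved to
have only non-periodic ground states.

In this paper, we construct an open set of them. Fix any range $R\ge 2$,
and let $\cV_R$ be the space of $C^2$ functions on $[0,\infty)$ that
vanish on $[R,\infty)$, with the $C^2$ norm. We find a smooth
$V_0\in\cV_R$ such that the following holds for \emph{every} $V\in\cV_R$
close to $V_0$. In configurations of asymptotically minimal energy, almost
all particles have surroundings that approach those of a Delone set $Y$,
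which depends on $V$. The hull of $Y$ is topologically conjugate to a
Spectre tiling space, so $Y$ is non-periodic and pure-point diffractive
(Theorem~\ref{thm:main}). Every periodic configuration has strictly larger
energy per particle (Corollary~\ref{cor:periodic}).

The main difficulty is the perturbation. It changes the energy of each
local pattern, and it deforms the whole structure elastically. Both
effects are proportional to the number of particles, while a competitor,
such as a periodic approximant, may have an arbitrarily small density of
defects. We must show that the possible gain is a small multiple of the
\emph{number of defects}. The reason this is true is a computation in
\cite{BGMS}. A radial potential only sees rotation-invariant quantities,
and the rotation-invariant part of the second cohomology is spanned by the
area and one class that contracts under inflation. The link between
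cohomology, fluctuations and mass transport goes back to \cite{Sadun,KS}.
Our use of generic distances is in the spirit of \cite{BK,GTT}, and the
idea of controlling elastic terms near defects by the rigidity estimate of
\cite{FJM} is due to Theil \cite{Theil}. \smallskip

The paper is organized as follows. Section~\ref{sec:hex} collects what we
need about the Spectre, and Section~\ref{sec:coh} turns its cohomology
into bounds on fluctuations. In Section~\ref{sec:pot}, we construct $V_0$.
In Section~\ref{sec:relax}, we find the equilibrium into which the Spectre
relaxes under a perturbed potential. Section~\ref{sec:defects} compares an
arbitrary configuration with this equilibrium, and
Section~\ref{sec:main} draws the conclusions.

\section{Marked hexagons and their supertiles}\label{sec:hex}

Identify $\RR^2$ with $\CC$, put $\xi=\mathrm{e}^{2\pi\mathrm{i}/6}$, and
let $C_6=\{\xi^j : j\in\ZZ\}$. The points of the triangular lattice
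$\Lambda=\ZZ[\xi]$ are called \emph{sites}, and
$B_r=\{x\in\Lambda: |x|\le r\}$. We write $\cG$ for the group of motions
$x\mapsto\zeta x+w$ with $\zeta\in C_6$ and $w\in\Lambda$. The letters $C$
and $c$ denote positive constants that may change from line to line.

The tiles of a Spectre tiling group into nine types of meta-tiles, which
can be drawn as regular hexagons with marked edges
\cite[Fig.~4.2]{Spectre}, \cite[Fig.~3]{BGMS}. We place them on the
Voronoi cells of $\Lambda$. A \emph{label} is a pair $(t,\zeta)$ of a type
$t\in\{1,\dots,9\}$ and an orientation $\zeta\in C_6$. A labeling of a set
of sites is \emph{matching} if the markings fit along all common edges.
Let $\Xi$ be the compact space of matching labelings $\omega$ of
$\Lambda$, on which $\cG$ acts. A patch is \emph{legal} if it occurs in an
element of $\Xi$.

By the substitution $\sigma$, we always mean the square of the
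substitution of \cite{Spectre}, which preserves handedness and commutes
with rotations. When the hexagons are replaced by the CASPr tiles of
\cite[Sec.~4]{BGMS}, it becomes a primitive inflation with factor
\[
   \lambda \, = \, 4+\sqrt{15}\, .
\]
This replacement distorts distances by a bounded factor. Every matching
labeling composes uniquely into matching supertiles
\cite[Sec.~5]{Spectre}, and the composition is local by compactness.
Moreover, the label of a supertile forces the tiles along its border
\cite[Sec.~4]{BGMS}. We use these results in the form of the first two
facts below. The other two are from \cite{BGMS}.

\begin{itemize}
\item[(S1)] Under translations, $\Xi$ is minimal and uniquely ergodic, and
  no element has a period.
\item[(S2)] The supertiles of level $n$ have diameter at most
  $C\lambda^n$, and a ball of radius $\lambda^n$ meets at most $C$ of
  them. The supertile of level $n$ at a site, with its label, is
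  determined by $\omega$ within distance $C\lambda^n$. Conversely, its
  label determines $\omega$ within distance $c\lambda^n$ of the supertile.
\item[(S3)] A \emph{cochain} is a function on the $54$ labels. It is a
  \emph{coboundary} if it is the net outflow of a flow across the edges
  that depends only on their markings and directions. The substitution
  acts on cochains by summation over supertiles. On cochains modulo
  coboundaries, its non-zero eigenvalues are as follows, sorted by the
  eigenvalue of the rotation by $60$ degrees
  \cite[Thm.~1 and its proof]{BGMS}.
\[
\begin{array}{c|cccc}
  \text{rotation} & 1 & \xi^{\pm1} & \xi^{\pm2} & -1 \\ \hline
  \rule{0pt}{2.6ex}\sigma & \lambda^{2},\ \lambda^{-2} &
  \lambda,\ \lambda^{-1} & 1 & 1,\ 1
\end{array}
\]
\item[(S4)] The continuous hull of the hexagon tilings is topologically
  conjugate to the Spectre tiling space, up to rotation and scale. It has
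  pure-point dynamical spectrum, which is a module of rank $4$
  \cite[Thms.~4 and 9, Sec.~6]{BGMS}.
\end{itemize}

We first note that a defect can only disturb the hierarchy on scales that
are at least comparable to its distance.

\begin{lemma}\label{lem:core}
  Every matching labeling of\/ $B_L$ is legal on\/ $B_{cL}$.
\end{lemma}

\begin{proof}
  We may assume that $L$ is large. By compactness, for each $r$ there is
  an $r'$ such that every matching labeling of $B_{r'}$ is legal on $B_r$.
  Thus all patches of any fixed size are legal, outside a boundary layer
  of bounded width. Laying down CASPr tiles in place of the hexagons, we
  get a matching patch that covers a disc of radius $cL$. Again up to a
  layer of bounded width, it composes into a matching patch of supertiles.
  We shrink this by $\lambda$ and repeat. Each step replaces the radius
  $s$ by at least $s/\lambda-C$. After $n$ steps, with
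  $\lambda^n\asymp L$, we still have a patch that is large enough for its
  central part to be legal. Inflating that part $n$ times recovers the
  original patch on a disc of radius comparable to $L$.
\end{proof}

\section{Cohomology and fluctuations}\label{sec:coh}

A \emph{field} is a continuous function $f(\omega,x)$ on
$\Xi\times\Lambda$ that is unchanged when $\omega$ and $x$ are translated
together. We write $\mean{f}$ for its mean, and often suppress $\omega$ or
$x$. A field is \emph{invariant} if $f(\zeta\omega,\zeta x)=f(\omega,x)$
for all $\zeta\in C_6$. It is \emph{even} if this holds for $\zeta=-1$,
and \emph{odd} if $\zeta=-1$ changes its sign. Odd fields have mean zero
by (S1). We call $f$ \emph{local at scale} $r\ge1$ if $f(\omega,x)$
depends only on the labels in $x+B_{Cr}$. Its \emph{mass} at scale $r$ is
\[
   m_r(f) \, = \, \sup_{\omega} \sum_{x\in B_r} |f(\omega,x)| .
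\]
Note that $|\mean{f}|\le Cr^{-2}m_r(f)$.

A \emph{transport} is a function $p(\omega,x,x')$, antisymmetric in
$x,x'$, with the same behavior under translations. It is local at scale
$r$ if it vanishes for $|x-x'|>Cr$ and depends only on the labels in
$x+B_{Cr}$. Its divergence is $\dv p(x)=\sum_{x'}p(x,x')$, and its mass is
that of the field $\sum_{x'}|p(x,x')|$.

\begin{lemma}\label{lem:transport}
  Let\/ $f$ be local at scale\/ $r$, with\/ $\mean{f}=0$. There are
  fields\/ $f=f_0,f_1,\dots$ and transports\/ $p_0,p_1,\dots$ with
\[
   f_j-f_{j+1} \, = \, \dv p_j ,
\]
  such that\/ $f_j$ and\/ $p_j$ are local at scale\/ $\lambda^j r$ and
  have mass at most\/ $C\lambda^{\beta j}m_r(f)$ at that scale. One can
  take\/ $\beta=9/8$ in general, $\beta=1/8$ if\/ $f$ is even, and\/
  $\beta=-1$ if\/ $f$ is invariant. In the last case, all\/ $f_j$ and\/
  $p_j$ can be chosen invariant.
\end{lemma}

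\begin{proof}
  By (S2), there is an $n$ with $\lambda^n\asymp r$ such that the sum of
  $f$ over a supertile of level $n$ depends only on its label. This gives
  a cochain $\vartheta$ of size $O(m_r(f))$. It lies in the space $W$ of
  all cochains of mean zero that have the symmetry under consideration.
  The eigenvalue $\lambda^2$ is simple, and the mean is its left
  eigenvector. So, by (S3), the spectral radius of $\sigma$ on $W$ modulo
  coboundaries is $\lambda$, $1$ or $\lambda^{-2}$ in the three cases.
  Each time, it is less than $\lambda^{\beta}$.

  Fix a complement of the coboundaries in $W$. Let $\vartheta_1$ be the
  projection of $\vartheta$ to this complement, and let $\vartheta_{j+1}$
  be that of $\sigma\vartheta_j$. Then $\vartheta_j$, and the coboundary
  that was discarded to obtain it, have size
  $O(\lambda^{\beta j}m_r(f))$. Mark one site in each supertile, depending
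  only on its level and label, and compatibly with rotations. For $j\ge1$,
  let $f_j$ carry the values of $\vartheta_j$ at the marked sites of level
  $n+j-1$, and vanish elsewhere. To pass from $f_j$ to $f_{j+1}$, move all
  values to the marked sites of level $n+j$, and then remove the
  coboundary by a flow between the marked sites of adjacent supertiles. By
  (S2), this transport has the stated properties. In the invariant case,
  we average it over $C_6$.
\end{proof}

Elastic fields are not local, so we need a way to approximate them. Fix a
smooth radial function $0\le\psi\le1$ that is supported in the unit disc
and equals $1$ on the disc of radius $1/2$. Let $\psi_r$ be the multiple
of $\psi(\cdot/r)$ whose sum over $\Lambda$ is $1$. For each legal patch
on a ball $w+B_{10r}$, choose an extension in $\Xi$. Since $\cG$ acts
freely on labeled sites, this can be done $\cG$-equivariantly. Write
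$\omega^w$ for the chosen extension of the restriction of $\omega$ to
$w+B_{10r}$, and put
\begin{equation}\label{eq:approx}
   f^{(r)}(\omega,x) \, = \sum_{w}\psi_r(x-w)\, f(\omega^w,x).
\end{equation}
This field is local at scale $r$ and has the symmetries of $f$.

We say that $f$ has \emph{order} $\nu$, with constant $m$, if $|f|\le m$
and
\[
   \sum_{x\in B_r}|f(\omega,x)-f(\omega',x)| \, \le \, m\, r^{\nu}
   \quad\text{whenever $r\ge1$ and $\omega=\omega'$ on $B_{2r}$.}
\]
Then $m_r(f-f^{(r)})\le Cmr^{\nu}$. A \emph{test function of scale} $L$ is
a function on $\Lambda$, supported in a ball of radius $CL$, whose $j$-th
differences are bounded by $C_jL^{-j}$ for all $j\ge0$.

\begin{lemma}\label{lem:average}
  Let\/ $f$ have mean zero and order\/ $\nu$, with constant\/ $m$. Suppose
  that\/ $\nu=3/2$, or that\/ $\nu=1/2$ and\/ $f$ is even. Then, for all\/
  $\omega$ and all test functions\/ $\varphi$ of scale\/ $L\ge1$,
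\[
   \Bigl|\sum_x\varphi(x)f(\omega,x)\Bigr| \, \le \, C\, m\, L^{\nu}.
\]
\end{lemma}

\begin{proof}
  First, let $f$ be any field of mean zero that is local at scale
  $r\le L$. Put $r_j=\lambda^jr$, choose $J$ with $r_J\asymp L$, and write
  $f=f_J+\sum_{j<J}\dv p_j$ by Lemma~\ref{lem:transport}. Let
  $\mu_j=(r_j/r)^{\beta}m_r(f)$. The term $f_J$ contributes $O(\mu_J)$,
  while
\begin{equation}\label{eq:parts}
   \sum_x\varphi\,\dv p_j \, = \, \tfrac12\sum_{x,x'}p_j(x,x')
   \bigl(\varphi(x)-\varphi(x')\bigr)
\end{equation}
  is $O(\mu_jL/r_j)$. Summing with $\beta=9/8$ gives
\begin{equation}\label{eq:general}
   \Bigl|\sum\varphi f\Bigr| \, \le \, C\,(L/r)^{9/8}\, m_r(f).
\end{equation}

  If $f$ is even, we use $\beta=1/8$ and expand $\varphi(x')-\varphi(x)$
  in \eqref{eq:parts} to first order, using differences along a basis of
  $\Lambda$. The remainder is $O(r_j^2/L^2)$ and contributes $O(\mu_j)$.
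  The main term pairs first differences of $\varphi$ with the components
  of $\sum_{x'}p_j(x,x')(x'-x)$. These are local at scale $r_j$ and have
  mass $O(r_j\mu_j)$. We may subtract their means, because differences of
  $\varphi$ sum to zero. By \eqref{eq:general}, the main term is
  $O((L/r_j)^{1/8}\mu_j)$. There are $O(1+\log(L/r))$ values of $j$, so
\begin{equation}\label{eq:even}
   \Bigl|\sum\varphi f\Bigr| \, \le \, C\,(L/r)^{1/4}\, m_r(f).
\end{equation}

  Now let $f$ be as in the lemma, and assume that $L$ is a power of $2$.
  Write $f$ as the sum of $f^{(1)}$, the fields $f^{(2r)}-f^{(r)}$ for
  $r=1,2,4,\dots,L/2$, and $f-f^{(L)}$, and subtract from each term its
  mean. The last term contributes $O(mL^{\nu})$ by its mass. The others
  are local at scale $r$ with mass $O(mr^{\nu})$. Since $3/2>9/8$ and
  $1/2>1/4$, the bounds \eqref{eq:general} or \eqref{eq:even} add up to
  $O(mL^{\nu})$.
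\end{proof}

\section{Nine molecules and one potential}\label{sec:pot}

We represent each marked hexagon by a small group of particles near its
center. Let $k$ be a large integer, and let $0<\eta\le1/100$. Choose
$9k$ points $a_{t,i}$, with $1\le t\le9$ and $1\le i\le k$, in the disc of
radius $\eta$ about $0$, such that their $18k$ coordinates are
algebraically independent over $\QQ$. We call them \emph{atoms}, and call
$\cM_t=\{a_{t,1},\dots,a_{t,k}\}$ the \emph{molecule} of type $t$. A
labeling $\omega$ gives the \emph{ideal configuration}
\[
   y_0(\omega,x,i) \, = \, x+\zeta\, a_{t,i},
   \qquad\text{where } \omega(x)=(t,\zeta).
\]
A triple $(t,g,t')$ is \emph{matching} if $g\in\cG$ moves the standard
hexagon of type $t'$ to a matching position next to the standard hexagon
of type $t$. Let $\Delta_0$ be the set of distances between distinct atoms
of the same molecule. Let $\Delta_1$ be the set of distances between
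$\cM_t$ and $g\cM_{t'}$, over all matching triples. These finite sets lie
in $(0,2\eta]$ and $[1-2\eta,1+2\eta]$, respectively. Although the
particles carry no labels, the distances are enough to recover them.

\begin{lemma}\label{lem:decode}
  There is an absolute constant\/ $k$ for which the following holds.
\begin{enumerate}
\item A planar set of at least\/ $k$ points, with all distances in\/
  $\Delta_0$, is congruent to a molecule.
\item If\/ $g$ is an isometry and all distances between\/ $\cM_t$ and\/
  $g\cM_{t'}$ lie in\/ $\Delta_1$, then\/ $(t,g,t')$ is matching.
\end{enumerate}
\end{lemma}

\begin{proof}
  We work in the field of real numbers that are algebraic over the
  coordinates of the atoms. The partial derivatives with respect to these
  coordinates extend uniquely to commuting derivations of this field. A
  quantity \emph{depends} on an atom if one of the two corresponding
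  derivatives does not annihilate it.

  (1) Move the set so that one point is $0$ and another lies on the real
  axis. Every point is then determined, up to reflection, by its distances
  to these two. Hence it depends on at most six atoms, and only a bounded
  number of points depend on the same set of atoms. By the sunflower lemma
  \cite{ER}, any sufficiently large family of sets of size at most six has
  nine members whose pairwise intersections all coincide. For large $k$,
  we thus find eight points, each of which depends on some \emph{private}
  atom on which the other seven do not depend.

  Let $p,p'$ be two of them, with private atoms $a,a'$. Choose derivatives
  $\partial,\partial'$ with respect to $a,a'$ such that $\partial p\ne0$
  and $\partial'p'\ne0$. Suppose that $\partial p\cdot(p-p')=0$. Applying
  $\partial'$ gives $\partial p\cdot\partial'p'=0$, whence
  $\det(p-p',\partial'p')=0$. Applying $\partial$ now gives
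  $\det(\partial p,\partial'p')=0$, which is impossible for non-zero
  orthogonal vectors. So $|p-p'|^2$ depends on $a$, and likewise on $a'$.
  Therefore $a$ and $a'$ belong to one molecule, and
  $|p-p'|^2=|a-a'|^2$.

  Let $J=\partial p/\partial a$ and $J'=\partial p'/\partial a'$ be the
  Jacobians. Differentiating in $a$ gives $J^{T}(p-p')=a-a'$, and
  differentiating this in $a'$ gives $J^TJ'=I$. In particular, $J$ does
  not depend on $a$, so a second differentiation in $a$ gives $J^TJ=I$.
  Thus $J=J'$ is orthogonal and $p-p'=J(a-a')$. It follows that one
  isometry $g$ maps all eight private atoms to the eight points. Any point
  $q$ of the set is independent of one of these atoms, say $a$, with
  $p=ga$. The gradient of $|p-q|^2$ in $a$ is $2(a-g^{-1}q)\ne0$. Hence
  $|p-q|^2=|a-a''|^2$ for an atom $a''$ of the same molecule, and
  comparing gradients gives $q=ga''$.

  (2) Up to finitely many choices, $g$ is determined by two atoms of each
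  molecule and the four distances between them. So $g$ depends on at most
  $12$ atoms. If $k\ge14$, there are distinct atoms $a\in\cM_t$ and
  $a'\in\cM_{t'}$ on which it does not depend. Then $|a-ga'|^2$ depends on
  both, and so equals $|a-g'a'|^2$ for a matching triple $(t,g',t')$.
  Differentiating in $a$ gives $ga'=g'a'$. Differentiating this in $a'$
  shows that the linear parts agree, so $g=g'$.
\end{proof}

We fix this $k$. The value of $\eta$ will be chosen in
Section~\ref{sec:relax}, depending only on $k$ and $R$. By compactness,
there is a $\delta>0$, less than $\frac12\min\Delta_0$, such that no $k+1$
points have all their distances within $\delta$ of $\Delta_0$. With a
large constant $H$, let $V_0$ be a smooth function, constant near $0$ and
zero on $[3/2,\infty)$, that has the following properties.
\begin{itemize}
\item Within $\delta$ of $\Delta_1$, we have $V_0\ge-1$, with equality
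  exactly on $\Delta_1$, and $V_0''=1$ on $\Delta_1$. Everywhere else,
  $V_0\ge0$.
\item Within $\delta$ of $\Delta_0$, it vanishes exactly on $\Delta_0$,
  and $V_0(r)=(r-s)^4$ near each $s\in\Delta_0$.
\item On the rest of $[0,5/4]$, we have $V_0\ge H$.
\end{itemize}
From now on, $V\in\cV_R$ satisfies $\|V-V_0\|_{C^2}\le\eps\le1$. The
number $\eps$ is chosen last. Constants may depend on $R$ and $V_0$, but
never on $\eps$, $V$ or the configuration.

A configuration is \emph{admissible} if each of its distances below $5/4$
is within $\delta$ of $\Delta_0\cup\Delta_1$.

\begin{lemma}\label{lem:prune}
  If\/ $H$ is large, every finite configuration can be made admissible by
  deleting particles, in such a way that the energy drops by at least the
  number of deleted particles.
\end{lemma}

\begin{proof}
  Divide the plane into squares of diameter $\frac12\min\Delta_0$, and let
  $n_1,n_2,\dots$ be those occupation numbers that are at least $2$. Since
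  $V\ge-2$, the pairs that involve a particle of such a square have total
  energy at least $\sum_i\bigl((H-1)\binom{n_i}{2}-Cn_i^2\bigr)$, with $C$
  independent of $H$. For large $H$, this is at least $\sum_i n_i$, and we
  delete these particles. Each remaining particle interacts with at most
  $C$ others. As long as a forbidden distance occurs, deleting one of its
  endpoints lowers the energy by at least $H-1-2C\ge1$.
\end{proof}

An admissible configuration splits into \emph{clusters} of diameter at
most $3\eta$, at mutual distances of at least $1-3\eta$. Each has at most
$k$ particles. Fix $\delta_1>0$ so small that a set within $\delta_1$ of a
congruent copy of a molecule, or of a matching pair of molecules,
determines that molecule or pair together with the numbering of its
particles. We also require $V_0''\ge3/4$ within $3\delta_1$ of $\Delta_1$,
and $V_0''\ge0$ within $3\delta_1$ of $\Delta_0$.

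A cluster is \emph{good} if there are an $\omega\in\Xi$ and an isometry
$g$ such that, for every $x\in B_{R+5}$, some cluster agrees with
$g\,y_0(\omega,x,\cdot)$ up to displacements less than $\delta_1$, with
the given cluster belonging to $x=0$. Admissibility leaves no room for
further particles between these clusters. All other clusters are
\emph{bad}. The \emph{share} of a particle is half the sum of its
interactions, and the share of a cluster is the sum of the shares of its
particles.

\begin{lemma}\label{lem:gap}
  In an admissible configuration, every particle has\/ $V_0$-share at
  least\/ $-3k$. There are constants\/ $\gamma>0$ and\/ $R_1$ such that
  every bad cluster lies within distance\/ $R_1$ of a particle whose\/
  $V_0$-share is at least\/ $-3k+\gamma$.
\end{lemma}

\begin{proof}
  Negative terms come only from particles at distances in
  $[1-3\eta,1+3\eta]$. Two such particles from different clusters are seen
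  at an angle greater than $2\pi/7$. So at most six clusters contribute,
  which proves the first claim.

  Suppose that equality holds throughout a large disc. Away from its
  boundary, each cluster then has $k$ particles and six neighbors, and all
  relevant distances lie exactly in $\Delta_0$ and $\Delta_1$. By
  Lemma~\ref{lem:decode}, the configuration there is congruent to the
  ideal configuration of a matching labeling. If the radius $R_1$ is
  large, this labeling is legal on $B_{R+5}$ by Lemma~\ref{lem:core}. The
  central cluster is then good, and stays good under small displacements.
  The second claim now follows by compactness.
\end{proof}

This already shows that $V_0$ enforces the Spectre order. The rest of the
paper deals with $V\ne V_0$, for which the ideal configurations are in
general not even in equilibrium.

\section{Relaxing the Spectre}\label{sec:relax}

For a map $y$ from $\Lambda\times\{1,\dots,k\}$ to $\RR^2$, let $Dy(x)$ be
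the \emph{array} of bond vectors
\[
   (Dy)_{hij}(x) \, = \, y(x+h,j)-y(x,i),
   \qquad h\in B_{R+1},\quad (h,j)\ne(0,i),
\]
and let $D^*$ be the formal adjoint of $D$. Near an ideal configuration,
the share of the cluster at $x$ is $\Phi(Dy(x))$, where
\[
   \Phi(Z) \, = \, \tfrac12\sum_{h,i,j}V\bigl(|Z_{hij}|\bigr).
\]
The forces are in equilibrium when $D^*\nabla\Phi(Dy)=0$. Define a linear
map $A$ on arrays by
\[
   (AZ)_{hij} \, = \, \tfrac12\,(h\cdot Z_{hij})\,h \ \text{ if } |h|=1,
   \qquad (AZ)_{hij} \, = \, 0 \ \text{ otherwise.}
\]
For $V=V_0$, we have $\nabla\Phi(Dy_0)=0$ and
$\nabla^2\Phi(Dy_0)=A+O(\eta)$, with a constant that depends only on $k$.
So, to leading order, the elasticity is that of a periodic network of
springs.

We call a displacement field $u$ \emph{equivariant} if
$u(\zeta\omega,\zeta x,i)=\zeta u(\omega,x,i)$, and an array-valued field
$F$ equivariant if
$F_{\zeta h,i,j}(\zeta\omega,\zeta x)=\zeta F_{hij}(\omega,x)$, for all
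$\zeta\in C_6$. Write $\|\cdot\|_r$ for the norm of $\ell^2(B_r)$, and put
\[
   [v]_r \, = \, \|Dv\|_r+r^{-1}\|v\|_r .
\]
Multiplication by a bounded function with Lipschitz constant $O(1/r)$
increases $[v]_r$ by at most a bounded factor. Let $\cB$ be the space of
equivariant array-valued fields with finite norm
\[
   \|F\|_{\cB} \, = \, \sup|F|+\sup\, r^{1/2}\,
   \|F(\omega)-F(\omega')\|_r .
\]
Here and below, the second supremum runs over all $r\ge R+1$ and all
$\omega,\omega'$ that agree on $B_{2r}$. By the Cauchy--Schwarz
inequality, the components of any $F\in\cB$ have order $1/2$.

\begin{lemma}\label{lem:linear}
  For each\/ $F\in\cB$, there is an equivariant field\/ $u$ with\/
  $D^*\!ADu=D^*F$ and
\[
   \sup|u|+\sup\, r^{1/2}\,[u(\omega)-u(\omega')]_r
   \, \le \, C\,\|F\|_{\cB},
\]
  where\/ $C$ depends only on\/ $k$ and\/ $R$. On bounded subsets of\/
  $\cB$, the map\/ $F\mapsto u$ is continuous for the uniform norms.
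\end{lemma}

\begin{proof}
  Let $\|F\|_{\cB}\le1$. On displacements whose sum over $i$ vanishes at
  each site, $D^*\!AD$ is multiplication by $3k$. This part of $u$ is thus
  a local linear expression in $F$, for which the claims are clear. On
  displacements that do not depend on $i$, the operator is a convolution
  with symbol $k\sum_{|h|=1}(1-\cos h\cdot q)\,h\otimes h$, and the
  right-hand side is
\[
   f(x) \, = \sum_h\bigl(F_h(x-h)-F_h(x)\bigr),
   \qquad F_h \, = \, k^{-1}\sum_{i,j}F_{hij}.
\]
  For a test function $\varphi$ of scale $L$, we have
  $\sum\varphi f=\sum_{x,h}(\varphi(x+h)-\varphi(x))F_h(x)$. Split the
  difference of $\varphi$ into its odd and even parts in $h$. They are
  $L^{-1}$ and $L^{-2}$ times test functions of sum zero, and the first is
  paired with the even field $F_h-F_{-h}$. Lemma~\ref{lem:average}, with
  $\nu=1/2$ and $\nu=3/2$ respectively, gives
\begin{equation}\label{eq:force}
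   \Bigl|\sum\varphi f\Bigr| \, \le \, C L^{-1/2}.
\end{equation}

  The symbol is smooth, positive definite away from the reciprocal
  lattice, and comparable to $|q|^2$ near $0$. A dyadic decomposition of
  its inverse gives a fundamental solution $G$ whose $j$-th differences
  are $O((1+|x|)^{-j})$ for $j\ge1$. By Plancherel's theorem, convolution
  with a second difference of $G$ is bounded on $\ell^2(\Lambda)$. For
  $L=1,2,4,\dots$, put
\[
   G_L(x) \, = \, \psi(x/L)\bigl(G(x)-G(L)\bigr),
   \qquad u_L \, = \, G_L*f .
\]
  Then $G_{2L}-G_L$ is a test function of scale $L$. By \eqref{eq:force},
  the $u_L$ converge to a field $u$, with
\begin{equation}\label{eq:tail}
   |u-u_L| \, \le \, CL^{-1/2}, \qquad |D(u-u_L)| \, \le \, CL^{-3/2}.
\end{equation}
  This gives the bound on $\sup|u|$ and the continuity in $F$. The
  operator maps $G_L$ to the unit mass at $0$ plus $L^{-2}$ times a test
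  function. So $u$ solves the equation, again by \eqref{eq:force}.

  Let $\omega=\omega'$ on $B_{2r}$, where we may assume that $r$ is large,
  and take $r/8<L\le r/4$. Near $B_r$, the difference
  $u_L(\omega)-u_L(\omega')$ involves only the restriction of
  $F(\omega)-F(\omega')$ to $B_{3r/2}$, which has $\ell^2$ norm
  $O(r^{-1/2})$. The first differences of $G_L$ have $\ell^1$ norm $O(L)$,
  and its second differences agree with those of $G$ up to $O(L^{-2})$.
  Hence $[u_L(\omega)-u_L(\omega')]_r\le Cr^{-1/2}$, and \eqref{eq:tail}
  gives the same bound for $u$. Finally, we average $u$ over $C_6$ to make
  it equivariant.
\end{proof}

\begin{theorem}\label{thm:relax}
  If\/ $\eta$ and then\/ $\eps$ are small enough, there are a number\/
  $\alpha$ and an equivariant field\/ $u$ such that the configuration\/
  $y_*=y_0+\alpha x+u$ and its force field\/ $F=\nabla\Phi(Dy_*)$
  satisfy\/ $D^*F=0$ and
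\begin{equation}\label{eq:small}
   |\alpha|+\|F\|_{\cB}+\sup|u|
   +\sup\, r^{1/2}\,[u(\omega)-u(\omega')]_r \, \le \, C\eps .
\end{equation}
  Moreover, with the bounded field\/ $b=y_*-(1+\alpha)x$, both tensor
  fields
\begin{equation}\label{eq:stress}
   \sum_{h,i,j}F_{hij}\otimes h \qquad\text{and}\qquad
   \sum_{h,i,j}F_{hij}\otimes(Db)_{hij}
\end{equation}
  have mean zero.
\end{theorem}

\begin{proof}
  Let $\bh$ be the constant array with $\bh_{hij}=h$, and note that
  $D^*\!A\bh=0$. For $Z\in\cB$, put $\cR(Z)=\nabla\Phi(Dy_0+Z)-AZ$. Let
  $u$ solve $D^*\!ADu=-D^*\cR(Z)$ as in Lemma~\ref{lem:linear}, and set
\[
   \alpha \, = \, -\,\frac{\mean{\cR(Z)\cdot\bh}}{A\bh\cdot\bh},
   \qquad Z' \, = \, \alpha\bh+Du .
\]
  Then $\|Z'\|_{\cB}\le C_*\|\cR(Z)\|_{\cB}$, where $C_*$ depends only on
  $k$ and $R$. We now fix $\eta$ so small that, for $V=V_0$, the Hessian
  of $\Phi$ at each ideal array is within $1/(4C_*)$ of $A$. For small
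  $\eps$, the Hessian for $V$ is within $1/(2C_*)$ of $A$ on a fixed
  neighborhood of these arrays. If $\omega=\omega'$ on $B_{2r}$ and
  $r\ge R+1$, their ideal arrays agree on $B_r$. Therefore, for small $Z$,
\[
   \|\cR(Z)\|_{\cB} \, \le \, C\eps+\|Z\|_{\cB}/(2C_*).
\]
  So $Z\mapsto Z'$ maps a closed ball of radius $O(\eps)$ in $\cB$ to
  itself. In the uniform norm, this ball is compact by the
  Arzel\`a--Ascoli theorem, and the map is continuous. Schauder's theorem
  gives a fixed point $Z$. Then $F=AZ+\cR(Z)$ satisfies $D^*F=0$ and
  $\mean{F\cdot\bh}=0$, and \eqref{eq:small} holds.

  The second tensor in \eqref{eq:stress} has mean zero by summation by
  parts, since $D^*F=0$. Let $\tau$ be the mean of the first. Then
  $(1+\alpha)\tau$ is the mean of $\sum F_{hij}\otimes(Dy_*)_{hij}$, which
  is symmetric because each force is parallel to its bond. Also, $\tau$
  commutes with $C_6$ and has trace $\mean{F\cdot\bh}=0$. Hence $\tau=0$.
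\end{proof}

From now on, $\alpha$, $u$, $b$, $y_*$ and $F$ are as in this theorem. The
energy per particle of $y_*$ is
\[
   e \, = \, k^{-1}\mean{\Phi(Dy_*)} \, = \, -3k+O(\eps).
\]
Since $u^{(r)}-u=\sum_w\psi_r(\cdot-w)\,(u(\omega^w)-u(\omega))$, the
local approximations \eqref{eq:approx} satisfy
\begin{equation}\label{eq:ur}
   [u^{(r)}(\omega)-u(\omega)]_r \, \le \, C\eps\, r^{-1/2}.
\end{equation}

\section{The cost of defects}\label{sec:defects}

Let $X$ be a finite admissible configuration with $n\ge1$ clusters, of
which $\nb$ are bad. Clusters on the outer boundary are bad, so $\nb\ge1$.
We locate each cluster at one of its particles, the first one if it is
good. Let $\rho(P)$ be the distance from the cluster $P$ to the nearest
bad one. For $r\ge1$, the set $\{\rho\le r\}$ is covered by $\nb$ discs of
radius $r$, and so contains $O(r^2\nb)$ clusters.

Since $X$ may contain dislocations and grain boundaries, it can only be
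compared with $\Lambda$ locally. A \emph{chart} of radius $r$ at $P$
consists of an $\omega\in\Xi$ and an injection
$y\colon B_r\times\{1,\dots,k\}\to X$. It must send $0$ to $P$, sites to
good clusters, and adjacent sites to adjacent clusters, with the types,
numberings and matching triples that $\omega$ prescribes. On a ball
contained in two charts, the change of coordinates is an element of $\cG$.

\begin{lemma}\label{lem:chart}
  There are constants\/ $c_0$ and\/ $\rho_0$ such that every\/ $P$ with\/
  $\rho(P)\ge\rho_0$ has a chart of radius\/ $c_0\rho(P)$. It distorts
  distances between clusters by a factor of at most\/ $2$, and covers all
  clusters within distance\/ $c_0\rho(P)/3$ of\/ $P$.
\end{lemma}

\begin{proof}
  Put $\rho=\rho(P)$. Stepping from $P$ to adjacent clusters defines a map
  from $B_{\rho/2}$ to good clusters, together with a matching labeling.
  It is well defined because it is consistent around each lattice
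  triangle. Its piecewise affine extension is a local homeomorphism that
  distorts the lengths of paths by a factor of less than $3/2$. By lifting
  straight segments from $P$, we get a $3/2$-Lipschitz inverse on the disc
  of radius $\rho/4$ about $P$. So the map is $3/2$-bi-Lipschitz on
  $B_{\rho/10}$, and admissibility leaves no room for other clusters in
  its image. By Lemma~\ref{lem:core}, the labeling is legal on
  $B_{c_0\rho}$ for some $c_0\le1/10$.
\end{proof}

We take $\rho_0>R_1+1$ with $c_0\rho_0>R+5$, and put
$\cX=\{\rho\ge\rho_0\}$. An invariant field or transport that is local at
scale $r$ can be evaluated in a chart wherever $\rho\ge Kr$, for a large
constant $K$, and the result does not depend on the chart. The next lemma
is a form of the strict boundary property of \cite{Mie}, for invariant
fields and at all scales.

\begin{lemma}\label{lem:strict}
  Let\/ $f$ be invariant and local at scale\/ $r$, and let\/ $K$ be a
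  large enough constant. Then
\[
   \sum_{\rho(P)\ge Kr}f(P) \, = \, n\,\mean{f}+O\bigl(m_r(f)\,\nb\bigr).
\]
\end{lemma}

\begin{proof}
  The sum omits $O(r^2\nb)$ clusters, so we may assume $\mean{f}=0$. Apply
  Lemma~\ref{lem:transport} with $\beta=-1$, and let $\Sigma_j$ be the sum
  of $f_j$ over $\{\rho\ge K\lambda^jr\}$. Then $\Sigma_j-\Sigma_{j+1}$
  consists of the sum of $f_j$ over
  $\{K\lambda^jr\le\rho<K\lambda^{j+1}r\}$ and the sum of $\dv p_j$ over
  $\{\rho\ge K\lambda^{j+1}r\}$. By antisymmetry, only pairs that leave
  the latter set contribute to the second sum. All clusters involved thus
  have $\rho\asymp\lambda^jr$, and are covered by $O(\nb)$ balls of radius
  $\lambda^jr$ in charts. Hence
  $|\Sigma_j-\Sigma_{j+1}|\le C\lambda^{-j}m_r(f)\,\nb$. These bounds are
  summable, and $\Sigma_j=0$ for large $j$.
\end{proof}

We now build a reference configuration that is as well relaxed as the
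distance to the defects permits. For $j\ge0$, put $r_j=4^j(R+1)$ and
$u_j=u^{(r_j)}$, and let $u_{-1}=0$. With a large constant $K$, let
$\theta_j$ be the function of $\rho$ that is $0$ for $\rho\le Kr_j$, is
$1$ for $\rho\ge2Kr_j$, and is linear in between. In any chart, define
\[
   z_j \, = \, y_0+\alpha x+\sum_{l=0}^{j}\theta_l\,(u_l-u_{l-1})
   \qquad (j\ge-1),
\]
and let $z$ be the common value of $z_j$ for large $j$. A change of chart
alters $z_j$ by a rigid motion, so its bond lengths are well defined on
$\cX$. Note that $\theta_l=1$ for all $l<j$ wherever $\rho\ge Kr_j/2$.
Hence $z_j-y_0-\alpha x$ is, at each cluster, a convex combination of two
of the $u_l$, and is $O(\eps)$. Put $L_P=c_0\rho(P)/1000$. If $\rho(P)$ is
large, \eqref{eq:ur} gives, in a chart $(\omega,y)$ at $P$,
\begin{equation}\label{eq:z}
   [z-y_*(\omega)]_{20L_P} \, \le \, C\eps\, L_P^{-1/2}.
\end{equation}

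\begin{lemma}\label{lem:reference}
  We have\/ $\sum_{\cX}\bigl(\Phi(Dz)-ke\bigr)=O(\eps\,\nb)$.
\end{lemma}

\begin{proof}
  Let $e_j$ be the mean of $\Phi(D(y_0+\alpha x+u_j))$, so that
  $e_j\to ke$. The field $\Phi(Dz_{-1})+3k^2$ is invariant, local at scale
  $r_0$, and $O(\eps)$. By Lemma~\ref{lem:strict},
\begin{equation}\label{eq:base}
   \sum_{\cX}\bigl(\Phi(Dz_{-1})+3k^2\bigr)
   \, = \, n\,(e_{-1}+3k^2)+O(\eps\,\nb).
\end{equation}

  Fix $j\ge0$, and put $r=r_j$ and $v=z_j-z_{j-1}$. To remove the term of
  first order in $v$, define
\[
   q(x) \, = \sum_w F(\omega^w,x)\cdot D\bigl(\psi_r(\cdot-w)\,v\bigr)(x),
   \qquad d \, = \, \Phi(Dz_j)-\Phi(Dz_{j-1})-q ,
\]
  with $\omega^w$ as in \eqref{eq:approx}. Both functions are independent
  of the chart, and vanish where $\rho\le 3Kr/4$. For each cluster $w$,
  the sum over $x$ of its term in $q$ takes place in one chart, and
  vanishes because $D^*F=0$. So $\sum_{\cX}q=0$. On the other hand,
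\[
   F(\omega)\cdot Dv-q \, = \sum_w\bigl(F(\omega)-F(\omega^w)\bigr)
   \cdot D\bigl(\psi_r(\cdot-w)\,v\bigr),
\]
  and $\Phi(Dz_j)-\Phi(Dz_{j-1})-F(\omega)\cdot Dv$ is bounded by
  $C\bigl(|D(z_{j-1}-y_*)|+|Dv|\bigr)|Dv|$. By \eqref{eq:small},
  \eqref{eq:ur} and the Cauchy--Schwarz inequality, the sum of $|d|$ over
  any ball of radius $r$ is $O(\eps^2/r)$.

  Where $\rho\ge3Kr$, the function $d$ agrees with the field that is
  defined by the same formulas with all cutoffs equal to $1$. This field
  is invariant and local at scale $r$, with mass $O(\eps^2/r)$. Its mean
  is $e_j-e_{j-1}$, because the corresponding $q$ has mean zero by the
  same exchange of summations. The remaining clusters contribute
  $O(\eps^2\nb/r)$ to $\sum d$. Lemma~\ref{lem:strict} thus gives
\[
   \sum_{\cX}\bigl(\Phi(Dz_j)-\Phi(Dz_{j-1})\bigr)
   \, = \, n\,(e_j-e_{j-1})+O(\eps^2\nb/r_j).
\]
  We add these identities for all $j\ge0$ to \eqref{eq:base}. The claim
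  follows, since $ke+3k^2=O(\eps)$ and $n-|\cX|=O(\nb)$.
\end{proof}

It remains to compare $X$ with the reference configuration. We measure the
strain by
\[
   s^2 \, = \sum_{|h|=1}\sum_{i,j}
   \bigl(|(Dy)_{hij}|-|(Dz)_{hij}|\bigr)^2,
   \qquad S \, = \sum_{\cX}s^2 .
\]
The rigidity estimate \cite[Thm.~3.1]{FJM} says that, for every $W^{1,2}$
map $f$ from a disc to $\RR^2$, there is a rotation $U$ with
$\|\nabla f-U\|_{L^2}\le C\,\|\dist(\nabla f,\mathrm{SO}(2))\|_{L^2}$,
where $C$ is an absolute constant. It has the following consequence. If
$L$ is large and the ball $B_{2L}$ of a chart lies in $\cX$, there is an
isometry $g$ with
\begin{equation}\label{eq:rigid}
   [y-gz]_L^2 \, \le \, C\sum_{B_{2L}}s^2 .
\end{equation}
Indeed, the points $z(x,1)$ lie within $2\eta$ of $(1+\alpha)x$, and
triangulate a region that contains the disc of radius $3L/2$. Let $f$ be
the piecewise affine map that sends them to the points $y(x,1)$. It has
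constant orientation, and on each triangle the distance from $\nabla f$ to
the orthogonal group is controlled by the changes of the three side
lengths. After a reflection, if necessary, the rigidity estimate and the
Poincar\'e inequality give \eqref{eq:rigid} for the particles with $i=1$.
The position of any other particle is a Lipschitz function of the first
particles of the six adjacent clusters and of its distances to them,
because differences of squared distances are affine in the position. This
proves \eqref{eq:rigid}.

\begin{lemma}\label{lem:elastic}
  We have\/
  $\sum_{\cX}\bigl(\Phi(Dy)-\Phi(Dz)\bigr)\ge\frac18S-C\eps\,(S+\nb)$.
\end{lemma}

\begin{proof}
  We begin with a partition of unity of Whitney type. Let $\rho_1$ be a
  large constant. Among the clusters with $\rho\ge\rho_1$, choose a
  maximal set of \emph{centers} $P$ whose discs of radius $L_P/10$ are
  disjoint. In this proof, $P$ and $Q$ denote centers. Normalizing the
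  functions $\psi(x/L_P)$, defined in a chart at $P$, we obtain
  $\chi_P\ge0$ with $\sum\chi_P\le1$, and with equality where
  $\rho\ge\rho_1$. In charts, $\chi_P$ extends to a smooth function whose
  $j$-th derivatives are $O(L_P^{-j})$. The balls of radius $20L_P$ lie in
  $\cX$ and have bounded overlap. In each dyadic range of $L_P$, there are
  $O(\nb)$ centers.

  Fix a chart $(\omega_P,y)$ at each center. Let $g_P$ be the isometry
  from \eqref{eq:rigid} for the radius $10L_P$, with linear part $U_P$,
  and put
\[
   v_P \, = \, y-g_Pz, \qquad F_P \, = \, U_PF(\omega_P).
\]
  Call $Q$ a neighbor of $P$ if the supports of $\chi_P$ and $\chi_Q$ come
  within distance $R+1$ in a chart; this includes $Q=P$. Let $a_P$ be the
  sum of $[v_Q]_{10L_Q}$ over the boundedly many neighbors of $P$. Then
\[
   \sum_P\bigl(a_P^2+L_P^{-1}\bigr) \, \le \, C\,(S+\nb).
\]
  We call a quantity \emph{negligible} if it is $O(\eps(S+\nb))$. In
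  particular, errors of size $O(\eps a_P^2)$ or $O(\eps a_PL_P^{-1/2})$
  for each center are negligible in total.

  Between corresponding bond lengths of $y$ and $z$, we have $V''\ge1/2$
  if $|h|=1$, and $V''\ge-\eps$ otherwise. With sums over the bonds of one
  cluster, Taylor's theorem gives
\[
   \Phi(Dy)-\Phi(Dz) \, \ge \, \tfrac18 s^2
   +\tfrac12\sum V'(|Dz|)\bigl(|Dy|-|Dz|\bigr)
   -\eps\sum\bigl(|Dy|-|Dz|\bigr)^2 .
\]
  Here $V'(|Dz|)=O(\eps)$. The last two terms are thus $O(\eps)$, and
  multiplying them by $\sum\chi_P$ causes a negligible error. On the
  support of $\chi_P$, their sum equals
  $U_P\nabla\Phi(Dz)\cdot Dv_P+O(\eps|Dv_P|^2)$. By \eqref{eq:z}, we may
  replace $U_P\nabla\Phi(Dz)$ by $F_P$. It is therefore enough to prove
  that
\[
   T \, = \sum_P\sum_x\chi_P\,F_P\cdot Dv_P
\]
  is negligible. The $O(\nb)$ centers with $\rho\le2\rho_1$ contribute
  $O(\eps)$ each to this and all following sums. So we may argue as if
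  $\sum\chi_P=1$ everywhere.

  Let $Q$ be a neighbor of $P$. We express everything in the chart at $P$,
  and write $L=L_P$ and $a=a_P$. The function $g_Qz-g_Pz=v_P-v_Q$ is
  affine in $z$ and has $\ell^2$ norm $O(aL)$ on $B_{2L}$. Hence it is
  $O(a)$ there, and $U_Q-U_P=O(a/L)$. Since $\omega_P$ and $\omega_Q$
  agree on $B_{4L}$, it follows from \eqref{eq:small} that
\[
   \|F_Q-F_P\|_{2L} \, \le \, C\eps\,\bigl(a+L^{-1/2}\bigr).
\]
  The equilibrium equation gives $\sum_xF_Q\cdot D(\chi_Qv_Q)=0$. We
  insert $\sum_P\chi_P=1$, sum over $Q$, and replace $F_Q$ by $F_P$, with
  a negligible error. Subtracting the result from $T$ shows that, up to
  negligible terms,
\[
   T \, = \sum_P\sum_x\chi_P\,F_P\cdot Dw_P, \qquad
   w_P \, = \, v_P-\sum_Q\chi_Qv_Q \, = \sum_Q\chi_Q\,(g_Qz-g_Pz).
\]

  By \eqref{eq:z}, replacing $z$ by $y_*(\omega_P)=(1+\alpha)x+b$ changes
  $\|Dw_P\|_{L}$ by $O(\eps aL^{-3/2})$. This is harmless, as
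  $\|F_P\|_{L}=O(\eps L)$. After the replacement,
  $w_P=\varphi(x)+M(x)\,b$, where the vector $\varphi$ and the matrix $M$
  are smooth, with $j$-th derivatives $O(aL^{-j})$ and $O(aL^{-j-1})$.
  Therefore
\[
   (Dw_P)_{hij} \, = \, \bigl(\partial_h\varphi+M\,(Db)_{hij}\bigr)
   +\bigl(\tfrac12\partial_h^2\varphi+(\partial_hM)\,b(x+h,j)\bigr)
   +O(aL^{-3}),
\]
  where $\partial_h$ is the derivative in the direction $h$. We multiply
  this by $\chi_PF_P$ and sum. The first bracket pairs $aL^{-1}$ times
  test functions with the components of the tensors \eqref{eq:stress}.
  These are even, have mean zero, and have order $1/2$ with constant
  $C\eps$. The second bracket pairs $aL^{-2}$ times test functions with
  the components of
\[
   \sum_{h,i,j}F_{hij}\otimes h\otimes h \qquad\text{and}\qquad
   \sum_{h,i,j}F_{hij}\otimes h\otimes b(x+h,j).
\]
  These are odd, hence of mean zero, and have order $3/2$ with constant
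  $C\eps$ by \eqref{eq:small}. By Lemma~\ref{lem:average}, each bracket
  contributes $O(\eps aL^{-1/2})$. The remainder contributes
  $O(\eps aL^{-1})$. So $T$ is negligible.
\end{proof}

\begin{theorem}\label{thm:lower}
  If\/ $\eps$ is small enough, every finite admissible configuration\/ $X$
  satisfies
\[
   E(X) \, \ge \, e\,|X|+c\,(\nb+S).
\]
\end{theorem}

\begin{proof}
  There are $O(\nb)$ particles outside $\cX$. Their shares for $V$ and
  $V_0$ differ by $O(\eps)$, and $e=-3k+O(\eps)$. They include all the
  particles provided by Lemma~\ref{lem:gap}, each of which serves a
  bounded number of bad clusters. Together, they thus contribute at least
  $(\gamma/C-C\eps)\,\nb$ to $E(X)-e|X|$. The clusters in $\cX$ contribute
  $\sum_{\cX}(\Phi(Dy)-ke)$, which is at least
  $\frac18S-C\eps(S+\nb)$ by Lemmas~\ref{lem:reference}
  and~\ref{lem:elastic}.
\end{proof}

\section{The Spectre is a stable ground state}\label{sec:main}

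Let $Y(\omega)$ be the set of all points $y_*(\omega,x,i)$, and let $\YY$
be the set of all translates of the $Y(\omega)$. We give it the usual
topology, in which two Delone sets are close if they nearly agree on a
large disc. Given $r,\kappa>0$, call a particle $p$ of a configuration $X$
\emph{$(r,\kappa)$-ordered} if $X$ agrees with a congruent copy of an
element of $\YY$ on the disc of radius $r$ about $p$, after each particle
has been moved by at most $\kappa$. Congruences include reflections, since
a radial potential cannot prefer one handedness. Let $E_N$ be the infimum
of the energy over all configurations of $N$ particles.

\begin{theorem}\label{thm:main}
  For every\/ $R\ge2$, there is a smooth potential\/ $V_0$ with a
  neighborhood in\/ $\cV_R$ in which every potential\/ $V$ has the
  following properties.
\begin{enumerate}
\item The space\/ $\YY$ is topologically conjugate to the Spectre tiling
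  space, up to rotation and scale. Its elements are Delone sets without
  periods. They have pure-point diffraction, and their Bragg peaks
  generate a module of rank\/ $4$.
\item All elements of\/ $\YY$ have the same energy per particle\/ $e$, and
\[
   eN \, \le \, E_N \, \le \, eN+C\sqrt{N}.
\]
\item Let\/ $X_N$ be any configurations with\/ $|X_N|=N\to\infty$ and\/
  $E(X_N)/N\to e$. Then, for all\/ $r,\kappa>0$, the proportion of\/
  $(r,\kappa)$-ordered particles in\/ $X_N$ tends to\/ $1$.
\end{enumerate}
\end{theorem}

\begin{proof}
  (1) Scale the hexagon tilings by $1+\alpha$. Sending the tiling $\omega$
  to $Y(\omega)$ defines a continuous map from their hull onto $\YY$ that
  commutes with translations. For small $\eps$, each cluster of
  $Y(\omega)$ reveals its type and orientation, and the vectors between
  adjacent clusters reveal the differences of their sites. So a translate
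  of $Y(\omega)$ determines $\omega$ up to a lattice shift, and then
  determines the translation. The map is thus a conjugacy, and (S1) and
  (S4) apply. Pure-point dynamical spectrum implies pure-point
  diffraction, with the Bragg peaks generating the group of eigenvalues
  \cite[Thms.~7 and 9]{BL}.

  (2) The first claim follows from unique ergodicity. Let $X$ be any
  configuration of $N$ particles, and make it admissible by deleting $N'$
  of them as in Lemma~\ref{lem:prune}. Since $e<0$,
  Theorem~\ref{thm:lower} gives
\begin{equation}\label{eq:final}
   E(X)-eN \, \ge \, c\,(N'+\nb+S),
\end{equation}
  where $\nb$ and $S$ refer to the remaining particles. This proves the
  lower bound. For the upper bound, choose $r$ with
  $0\le N-k|B_r|\le C\sqrt N$. The mean of $\sum_{B_r}\Phi(Dy_*)$ over
  $\omega$ is $ke|B_r|$, so some $\omega$ gives at most this value. Take
  the corresponding clusters of $Y(\omega)$, and place the other particles
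  far apart. Only $O(\sqrt N)$ bonds have been cut.

  (3) By \eqref{eq:final}, the numbers $N'$, $\nb$ and $S$ are $o(N)$. Fix
  a large $L>2r$. For any $\rho'>0$ and $\kappa'>0$, all but $o(N)$
  clusters have $\rho\ge\rho'$, have no deleted particle within distance
  $L$, and satisfy $\sum_{B_{2L}}s^2\le\kappa'$ in their chart. At such a
  cluster, \eqref{eq:rigid} shows that $y$ is close to a congruent copy of
  $z$ on $B_L$. By \eqref{eq:z}, in turn, $z$ is close to a translate of
  $y_*(\omega)$ on $B_L$. Both errors tend to $0$ as $\kappa'\to0$ and
  $\rho'\to\infty$.
\end{proof}

\begin{coro}\label{cor:periodic}
  For every potential in a non-empty open subset of\/ $\cV_R$, each
  lattice-periodic configuration has energy per particle strictly greater
  than\/ $\lim E_N/N$. In particular, the potentials with a periodic
  ground state are not dense in\/ $\cV_R$.
\end{coro}

\begin{proof}
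  By Theorem~\ref{thm:main}(2), applied to large discs, a periodic
  configuration has energy per particle at least $e$. If equality held,
  part (3) would apply to these discs. As there are only finitely many
  particles modulo periods, each of them would be $(r,\kappa)$-ordered for
  all $r$ and $\kappa$. By compactness, the configuration would be
  congruent to an element of $\YY$, which has no periods.
\end{proof}

\begin{remark}
  The columns of the table in (S3) play different roles. The eigenvalue
  $\lambda^{-2}$ makes the series in Lemma~\ref{lem:strict} converge. The
  absence of the eigenvalue $\lambda$ from the even representations, to
  which stress and strain belong, makes the elastic fields decay fast
  enough. Every non-trivial representation has an eigenvalue of modulus at
  least $1$, so the argument does not extend to anisotropic
  perturbations. \exend
\end{remark}

As $V$ varies in our open set, the particles move and the lattice spacing
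changes, but the dynamical spectrum is merely rescaled. The potential
$V_0$ has a very large number of narrow wells, and we have not estimated
the size of its neighborhood. Our results say nothing about potentials
with a single well, about positive temperature, or about three dimensions.
They do show that any proof of periodic crystallization in the plane must
use more about the interaction than smoothness, isotropy, finite range and
genericity.

\end{document}
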